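\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}

\title{Stable Finite-Time Blow-Up of the\\ Plateau Flow for Jordan Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the half-harmonic map heat flow from the circle into a closed curve in $\R^3$, which is Struwe's gradient flow for the Plateau problem, can become singular in finite time. This happens for an open set of smooth Jordan curves in every knot class and, for each of them, for an open set of smooth initial maps of degree one. The solution concentrates a minimal disc at the scale $\lambda_*(T-t)/|\log(T-t)|^4$, with an explicit constant $\lambda_*$. The disc has two boundary branch points at which its trace reverses direction. It is a degenerate and unstable critical point, and it is stabilized by its own collapse. The key ingredient is the computation of the forces on the degenerate modes from the Hopf differential.
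\end{abstract}

\section{Introduction and main results}

For maps $u$ from $\T=\R/2\pi\Z$ into a closed submanifold of $\R^n$, the half-Dirichlet energy
\[
  E(u)=\tfrac12\|(-\Delta)^{1/4}u\|_{L^2}^2
\]
equals the Dirichlet energy of the harmonic extension of $u$ to the disc. Steepest descent in $L^2$ leads to the half-harmonic map heat flow
\begin{equation}\label{eq:flow}
  \partial_t u+\Pi_u(-\Delta)^{1/2}u=0,
\end{equation}
where $\Pi_u$ is the orthogonal projection onto the tangent space at $u$. If the target is a Jordan curve $\Gamma$, then $E$ is the Douglas functional and its critical points are minimal discs with boundary on $\Gamma$. Struwe~\cite{Struwe} proposed \eqref{eq:flow}, under the name \emph{Plateau flow}, as a gradient flow for the Plateau problem without the monotonicity constraint.

Half-harmonic maps go back to Da~Lio and Rivi\`ere~\cite{DLR}; see \cite{MS} for their relation to minimal surfaces. The flow was first studied by Wettstein, see \cite{Wettstein}. Struwe~\cite{Struwe} constructed global weak solutions that are smooth except at finitely many points, where minimal discs bubble off, and Wright~\cite{Wright} extended the uniqueness class. Struwe asked for initial data for which such a singularity actually occurs in finite time. The question is raised again in the work of Koch, Melcher and S\"uli~\cite{KMS} on the thresholding scheme and in \cite{KMNR}, where convergence of the full sequence and error estimates depend on the existence of a regular solution. For maps from $\R$ into the round circle, Sire, Wei and Zheng~\cite{SWZ} found blow-up in infinite time and conjectured that there is none in finite time. This was recently proved by Sire, Wei, Wu and Zheng~\cite{SWWZ}.

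For the harmonic map heat flow from surfaces, finite-time blow-up is due to Chang, Ding and Ye~\cite{CDY}, and precise rates were obtained by Rapha\"el and Schweyer~\cite{RS} and by D\'avila, del~Pino and Wei~\cite{DPW}. Topping~\cite{Topping} constructed singularities that are driven by a neck between the bubble and the rest of the map. Blow-up is also known for the harmonic map flow with free boundary~\cite{SWZfree}, which has the same stationary points as \eqref{eq:flow} but is a different evolution.

In this work we answer Struwe's question in the setting of the classical Plateau problem. The singularities that we find cannot be removed by perturbing the data or the curve.

\begin{theorem}\label{thm:main}
Every knot class contains a nonempty $C^\infty$-open set of smooth Jordan curves $\Gamma\subset\R^3$ with the following property. There are a constant $C_\Gamma>0$ and a nonempty open set of maps $u^0\in C^\infty(\T;\Gamma)$ of degree one for which the smooth solution of \eqref{eq:flow} has a finite maximal time of existence $T$, and
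\[
  \|\partial_xu(t)\|_{L^2}^2=\bigl(C_\Gamma+o(1)\bigr)\frac{|\log(T-t)|^4}{T-t}
  \qquad\text{as } t\uparrow T .
\]
\end{theorem}

In particular, $\Gamma$ may be real analytic and unknotted. Since every closed curve is intrinsically a circle, global regularity of \eqref{eq:flow} depends on the embedding of the target.

To describe the bubble, let $\gamma\colon\R/L\Z\to\Gamma$ be a parametrization by arc length, and regard $\Rh=\R\cup\{\infty\}$ as the boundary circle of the upper half-plane $\Hh$. A \emph{folded disc} is a smooth map $\omega\colon\Rh\to\R/L\Z$ of degree one such that $\gamma\circ\omega$ is half-harmonic and $\omega$ has exactly two critical points, the \emph{folds}: a nondegenerate local minimum at $0$ and a nondegenerate local maximum at $\infty$. By conformality (Section~\ref{sec:hopf}),
\[
  (-\Delta)^{1/2}(\gamma\circ\omega)=\omega'\,\nu
\]
with a smooth unit vector field $\nu$ on $\Rh$. Let $\mu_k=\int_\R y^k\omega'(y)^2\,dy$ for $-2\le k\le4$. We call $\omega$ \emph{admissible} if
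\begin{itemize}
\item[(F1)] the second variation of $E$ at $\omega$ is nonnegative on $H^{1/2}(\Rh)$, and its null space is spanned by the functions $y^k\omega'$, $-1\le k\le3$;
\item[(F2)] the differential of $\nu\colon\Rh\to\R^3$ vanishes at neither fold;
\item[(F3)] $\mu_0^2>\mu_{-1}\mu_1$.
\end{itemize}
At infinity we have $\omega'=2\alpha y^{-3}+O(y^{-4})$ with $\alpha>0$, and $\nu=\nu_\infty+\nu_1y^{-1}+O(y^{-2})$. We put
\[
  \kappa=\frac{|\nu_1|^2}{4\alpha},\qquad
  \lambda_*=\frac{\pi\mu_0}{2\kappa^2(\mu_0\mu_2-\mu_1^2)} .
\]

\begin{theorem}\label{thm:blowup}
Let the smooth Jordan curve $\Gamma\subset\R^3$ bound an admissible folded disc $\omega$. Then there is a nonempty open set of maps $u^0\in C^\infty(\T;\Gamma)$ of degree one for which $T<\infty$ and, as $t\uparrow T$,
\[
  u(\xi(t)+\lambda(t)y,t)\to\gamma(\omega(y))\quad\text{locally uniformly},\qquad
  \lambda(t)\|\partial_xu(t)\|_{L^2}^2\to\mu_0 .
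\]
Here $\xi(t)$ converges and
\[
  \lambda(t)=\bigl(\lambda_*+o(1)\bigr)\frac{T-t}{|\log(T-t)|^4}.
\]
The $L^2$-limit $u(T)$ takes values in a proper subarc of $\Gamma$, so that the degree is lost.
\end{theorem}

Theorem~\ref{thm:main} follows, with $C_\Gamma=\mu_0/\lambda_*$, once we know that such discs exist and persist:

\begin{theorem}\label{thm:discs}
The set of smooth Jordan curves in $\R^3$ that bound an admissible folded disc is $C^\infty$-open and meets every knot class.
\end{theorem}

As in \cite{Topping}, the collapse is driven by a neck. On a curve, an immersed disc offers no resistance to a neck, because a rotation of the parameter disc moves the point of attachment along $\Gamma$ at no cost. A fold does resist. Pulling it out by a distance $p$ costs an energy of order $p^3$ and produces a neck $\kappa p^2\log|y|$, and this leads to the laws
\[
  -\dot\lambda\approx\lambda_*\kappa^4p^4,\qquad (T-t)\dot p\approx-\kappa p^2 .
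\]
The difficulty is that folds come in pairs. The second fold is an inflection point of the energy and tends to retract. Condition (F3) says that the friction caused by the collapse pushes it the other way, and we show that the two effects reach a stable balance.

The fields $y^{-1}\omega'$ and $y^3\omega'$ are the forced Jacobi fields of B\"ohme and Tromba~\cite{BT}; for higher variations of the energy along such fields see \cite{Tromba}. The Hopf differential of a half-harmonic map is used as in \cite{MS}. The general strategy, an approximate profile with modulated parameters coupled to a linear outer problem, is that of \cite{RS,DPW}. Our initial maps are not monotone, and we do not decide whether a monotone parametrization can lead to blow-up.

Section~\ref{sec:prelim} contains the Hopf identities and the linear theory. Theorem~\ref{thm:discs} is proved in Section~\ref{sec:discs}. In Section~\ref{sec:profile} we construct approximate solutions, and in Section~\ref{sec:blowup} we prove Theorem~\ref{thm:blowup}.

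\section{Preliminaries}\label{sec:prelim}

\subsection{Poisson kernel and phase equation}

We work on $\R$ and on the circles $\T_\lambda=\R/(2\pi/\lambda)\Z$, which we identify with $[-\pi/\lambda,\pi/\lambda]$. In limits $\lambda\to0$, functions in $L^2(\T_\lambda)$ are extended by zero. We write $\jy=(1+y^2)^{1/2}$ and $\Lambda=(-\Delta)^{1/2}=H\partial_y$, where $H$ is the Hilbert transform. Thus
\[
  \Lambda f(y)=\mathrm{p.v.}\int\bigl(f(y)-f(z)\bigr)\mathsf k(y-z)\,dz,
\]
where $\mathsf k(y)=1/(\pi y^2)$ on $\R$, and $\mathsf k$ is the periodization of this function on $\T_\lambda$. The Poisson kernel $P_R$ of $e^{-R\Lambda}$ satisfies $\|P_R\|_{L^2}\le CR^{-1/2}$ and $\|\partial_RP_R\|_{L^2}\le CR^{-3/2}$ for $R\le1/\lambda$. On sums of a periodic and a linear function, $\Lambda$ annihilates the linear part and $P_R*$ preserves it. The energy density
\[
  e[f](y)=\int|f(y)-f(z)|^2\,\mathsf k(y-z)\,dz=2f\Lambda f-\Lambda(f^2)
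\]
obeys
\begin{equation}\label{eq:e}
  \|e[f]\|_{L^2}\le4\|f\|_{L^\infty}\|f'\|_{L^2}.
\end{equation}

For $u=\gamma(\theta)$, equation \eqref{eq:flow} becomes
\[
  \partial_t\theta=-\cT(\theta),\qquad \cT(\theta)=\gamma'(\theta)\cdot\Lambda\gamma(\theta).
\]
The linearization of $\cT$ is $\Lambda+\cK_\theta$, where
\begin{equation}\label{eq:K}
  \cK_\theta f(y)=\int\Bigl(g_1(\theta(y),\theta(z))f(y)+g_2(\theta(y),\theta(z))f(z)\Bigr)\mathsf k(y-z)\,dz,
\end{equation}
$g_1(\theta,\vartheta)=\gamma''(\theta)\cdot(\gamma(\theta)-\gamma(\vartheta))$ and $g_2(\theta,\vartheta)=1-\gamma'(\theta)\cdot\gamma'(\vartheta)$. Since $|\gamma'|=1$, we have $|g_i|\le C_0d^2$, where $d$ is the distance in $\R/L\Z$.

By \cite[Theorem~1.1 and Section~4]{Struwe}, smooth data have a unique smooth solution on a maximal interval $[0,T)$, and if $T<\infty$, then a fixed amount of energy concentrates on arbitrarily small balls. In particular, $T<\infty$ implies that $\|\partial_xu(t)\|_{L^2}$ is unbounded.

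\subsection{The Hopf differential}\label{sec:hopf}

By conformal invariance, $\Lambda u\,dy$ and $\cT(\theta)\,dy$ transform as one-forms under M\"obius transformations of $\Hh$. They are smooth on $\Rh$ if $u=\gamma(\theta)$ is. Set
\[
  G=u'+i\Lambda u,\qquad \Phi=G\cdot G=|u'|^2-|\Lambda u|^2+2i\,\theta'\cT(\theta).
\]

\begin{lemma}[Hopf identities]\label{lem:hopf}
Let $u'\in H^2(\R)$, and let $\cT(\theta)$ be supported in a compact interval $I$. Then
\[
  \Phi(y)=\frac2\pi\int_I\frac{\theta'(z)\cT(\theta)(z)}{z-y}\,dz\qquad\text{for } y\notin I .
\]
In particular, for large $|y|$,
\begin{equation}\label{eq:moments}
  \Phi(y)=-\frac2\pi\sum_{k\ge0}m_ky^{-k-1},\qquad m_k=\int_I z^k\,\theta'\cT(\theta)\,dz .
\end{equation}
If $\theta'(y_1)=0$ and $y_1\notin I$, then $N=\Lambda u(y_1)$ satisfies
\begin{equation}\label{eq:fold}
  \Phi(y_1)=-|N|^2,\qquad \Phi'(y_1)=-2N\cdot\Lambda u'(y_1),\qquad N\cdot\gamma'(\theta(y_1))=0 .
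\end{equation}
\end{lemma}

\begin{proof}
The components of $G$ belong to the Hardy space $\mathcal H^2(\Hh)$. Hence $\Phi\in\mathcal H^1(\Hh)$ is the Cauchy integral of its imaginary part. The identities \eqref{eq:fold} follow from $u'(y_1)=0$ and the vanishing of $\cT(\theta)$ near $y_1$.
\end{proof}

For a folded disc we get $\Phi=0$. Since the zeros of $\omega'dy$ on $\Rh$ are simple, $G=\omega'(\tau+i\nu)$ with $\tau=\gamma'(\omega)$ and a smooth unit field $\nu\perp\tau$. At a fold $d\tau=0$, so $d\nu$ is orthogonal to both $\tau$ and $\nu$. We lift $\omega$ to a real function and choose $\gamma$ so that $\omega(-\infty)=0$ and $\omega(+\infty)=L$. Let
\[
  Z_k=y^k\omega'\quad(-1\le k\le2),\qquad Z_3=\frac{(y^3+\beta y^2)\,\omega'}{2\alpha},
\]
where $\beta$ is chosen so that $Z_3=1+O(y^{-2})$. These functions are smooth on $\Rh$, and the first four lie in $L^2(\R)$. We fix $\zeta_{-1},\dots,\zeta_3\in C_c^\infty((1,2))$ with $\int\zeta_jZ_k=\delta_{jk}$.

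If $\phi=\rho\,\omega'$ is a linear combination of the $Z_k$, then $\rho G=\phi(\tau+i\nu)$ extends to a bounded holomorphic function on $\Hh$. The variation of $G$ in the direction $\phi$ is therefore
\begin{equation}\label{eq:dG}
  \delta G=\bigl(\phi\,(\tau+i\nu)\bigr)' .
\end{equation}
It follows that $\delta\Phi=0$, so every folded disc has the five Jacobi fields $Z_k$. The critical point $0$ moves by $-\phi'(0)/\omega''(0)$, and so the value $N$ of $\Lambda u$ at the critical point varies by
\begin{equation}\label{eq:dN}
  \delta N=(\phi\nu)'(0)-\phi'(0)\nu(0)=\phi(0)\,\nu'(0).
\end{equation}
The same formula holds at $\infty$ in the coordinate $-1/y$.

\subsection{The Jacobi operator}

Let $\cL=\Lambda+\cK_\omega$. Let $X$ be the space with norm $\|f\|_X=|f(0)|+\|f'\|_{L^2}$, so that $|f(y)|\le\jy^{1/2}\|f\|_X$. Let $\cS^m$ consist of the smooth functions with $|\partial^jf|\le C_{j,\delta}\jy^{m-j+\delta}$ for all $j\ge0$ and $\delta>0$.

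A function lies in $\cS^{-1}$ if and only if all its derivatives $\partial^i(y\partial)^jf$ lie in $L^r$ for all $1<r<\infty$. Since $H$ commutes with $\partial$ and $y\partial$, it preserves $\cS^{-1}$. From $yHg=H(yg)+\frac1\pi\int g$ we obtain
\begin{equation}\label{eq:H}
  Hg-\frac{y}{\pi\jy^2}\int g\ \in\ \cS^{-2}\qquad\text{for } g\in\cS^{-2}.
\end{equation}

\begin{lemma}\label{lem:L}
Assume \textup{(F1)}.
\begin{enumerate}
\item[\textup{(i)}] On $L^2(\R)$, the operator $\cL$ with domain $H^1$ is self-adjoint and nonnegative, and its kernel is spanned by $Z_{-1},\dots,Z_2$.
\item[\textup{(ii)}] The kernel of $\cL\colon X\to L^2$ is spanned by $Z_{-1},\dots,Z_3$, and its range is $\{Z_{-1},\dots,Z_2\}^\perp$.
\item[\textup{(iii)}] If $\phi\in X$ and $\cL\phi\in\cS^{-1}$, then $\phi\in\cS^0$. If $\cL\phi\in\cS^{-2}$, then $\Lambda\phi\in\cS^{-2}$ and $\phi'-cy\jy^{-2}\in\cS^{-2}$ for some $c\in\R$.
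\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cK_\omega\phi=V\phi+\int K(\cdot,z)\phi(z)\,dz$, where $V\,dy$ and $K\,dy\,dz$ are smooth densities on $\Rh$ and $\Rh^2$, and $K$ is symmetric. Thus $V\in\cS^{-2}$ and $|\partial_y^jK|\le C_j\jy^{-2-j}\langle z\rangle^{-2}$. In particular $\cK_\omega$ is bounded on $L^2$, and (i) follows from (F1).

The operator $\cK_\omega\colon X\to L^2$ is compact, and $\Lambda\colon X\to L^2$ is onto with the constants as its kernel. Hence $\cL$ has index one. A function orthogonal to the range lies in the kernel described in (i), so the cokernel has dimension at most four. The kernel has dimension at least five. This proves (ii).

For (iii) we use $\phi'=-H(\cL\phi-\cK_\omega\phi)$. First, $\cK_\omega\phi=O(\jy^{-3/2})$ gives $\phi'\in L^r$ for all $1<r<\infty$. Applying $\partial$ and $y\partial$ inductively gives $\phi'\in\cS^{-1}$. Then $\cK_\omega\phi\in\cS^{-2}$, and the last claim follows from \eqref{eq:H}.
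\end{proof}

\section{Existence of folded discs}\label{sec:discs}

In this section we also consider immersed curves and regular parametrizations that are not by arc length. The formula for $\cT$ and Lemma~\ref{lem:hopf} remain valid for them.

\subsection{Finite-dimensional reduction}

Let $\omega$ be a folded disc with (F1) for an immersed closed curve $\gamma_0$ in $\R^3$. On the circle $\Rh$, the Jacobi operator is elliptic and self-adjoint, with kernel spanned by the $Z_k$. For $\gamma$ close to $\gamma_0$ and small $s\in\R^2$, the implicit function theorem in $H^5(\Rh)$ thus gives $\theta$ close to $\omega$ and $f\in\R^5$ close to $0$ with
\[
  \gamma'(\theta)\cdot\Lambda\gamma(\theta)=\sum_{k=-1}^3f_k\zeta_k,\qquad
  \theta-\omega-s_1Z_{-1}-s_2Z_3\perp\zeta_{-1},\dots,\zeta_3 ,
\]
depending in a $C^1$ way on $(\gamma,s)$. The map $\theta$ has exactly two critical points, near $0$ and $\infty$, and they are nondegenerate. Let $N_1,N_2$ be the values of $\Lambda\gamma(\theta)$ there, in the coordinates $y$ and $-1/y$. Let $n_1,n_2$ be the values of $\tau\times\nu$ at the folds of $\omega$.

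\begin{lemma}\label{lem:reduction}
If $(\gamma,s)$ is close to $(\gamma_0,0)$ and $N_1\cdot n_1=N_2\cdot n_2=0$, then $\theta$ is, up to a M\"obius transformation close to the identity, a folded disc for $\gamma$ that satisfies \textup{(F1)}.
\end{lemma}

\begin{proof}
Move the critical points to $0$ and $\infty$, and let $m_k=\int y^k\theta'\cT(\theta)$ for $-1\le k\le3$. Since $\Phi=O(y^{-4})$, \eqref{eq:moments} gives $m_0=m_1=m_2=0$. Lemma~\ref{lem:hopf} in the coordinates $y$ and $-1/y$ gives $|m_{-1}|+|m_3|\le C(|N_1|^2+|N_2|^2)$. The matrix that takes $f$ to $(m_k)$ is close to the invertible matrix $(\int y^k\omega'\zeta_j)$. Hence
\[
  |f|\le C\bigl(|N_1|^2+|N_2|^2\bigr).
\]
By \eqref{eq:fold}, $N_i$ is orthogonal to the tangent, and its product with $\Lambda u'$ is $O(|f|)$. These two vectors are close to nonzero multiples of $\tau$ and $\nu$, so together with $n_i$ they form a basis of $\R^3$. Thus $|N_i|\le C|f|$, and $|f|\le C|f|^2$ forces $f=0$. By elliptic regularity $\theta$ is smooth.

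The sixth eigenvalue of the Jacobi operator on the circle stays positive under the perturbation. As there are five Jacobi fields, the first five eigenvalues vanish. This is (F1).
\end{proof}

\subsection{A planar model}

Let $\Omega\subset\Hh$ be a smooth bounded Jordan domain that contains $D^+=\Hh\cap\{|w|<10\}$. Let $Q\colon\overline\Omega\to\C$ be a smooth map that equals $w^3-3w$ on $D^+$ and is an orientation-preserving immersion with $|Q|\ge100$ on $\overline\Omega\cap\{|w|\ge10\}$. The polynomial itself is an example. Then $Q|_{\partial\Omega}$ runs once around an immersed closed curve $\Gamma_0$. It reverses direction at $w=\pm1$, so that the segment $[-2,2]$ is covered three times. By general position we may assume that $\Gamma_0$ has only finitely many multiple points, all of them transversal double points.

As long as this segment is straight, (F3) need not hold, and so we bend it. Choose $\chi\in C_c^\infty((-1,1)\times(-10,10);[0,1])$ with $\chi=1$ near $0$ and $|\partial_2\chi|\le\frac14$. For $x=x_1+ix_2$ and $0\le t\le1$ let
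\[
  S_t(x)=x-it\chi(x)\sqrt{x_1^2+(1-t)^2}.
\]
These maps are uniformly bi-Lipschitz, and they are diffeomorphisms for $t<1$. The curves $\Gamma_t=S_t(\Gamma_0)$ all have the same double points.

\begin{lemma}\label{lem:planar}
For some $t\in[0,1)$, the immersed curve $\Gamma_t\subset\C$ bounds a folded disc that satisfies \textup{(F1)} and \textup{(F3)}.
\end{lemma}

\begin{proof}
By the measurable Riemann mapping theorem there is a unique quasiconformal map $\varphi_t\colon\Hh\to\Omega$ that sends $\infty,0,1$ to $-1,1,2$ and makes $F_t=S_t\circ Q\circ\varphi_t$ holomorphic. We use the following standard facts \cite{AB,ES}. If Beltrami coefficients are uniformly bounded away from modulus one and converge almost everywhere, then the normalized solutions converge uniformly. Where the coefficients are smooth up to the boundary, the solutions are diffeomorphisms up to the boundary, and where the coefficients converge smoothly, so do the solutions.

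Hence for $t<1$ the map $F_t$ is smooth on $\Hh\cup\Rh$ and depends continuously on $t$. Its differential vanishes only at $0$ and $\infty$, to first order. Its trace defines a folded disc $\omega$ with $\mu_k=\int y^k|F_t'|^2$.

\emph{Proof of \textup{(F1)}.} For the harmonic extension $U$ we have $E=\int\det\nabla U+2\int|\bar\partial U|^2$, and the first term is the same for all maps of degree one. So the second variation in the direction $\phi$ is $4\int|\bar\partial Y|^2$, where $Y$ is the harmonic extension of $\tau\phi$. If it vanishes, then $\phi$ is smooth and $Y/F_t'$ is holomorphic. This function is real on $\R\setminus\{0\}$, and it is $O(|z|^{-1})$ at $0$ and $O(|z|^3)$ at $\infty$. By reflection it is a linear combination of $z^{-1},\dots,z^3$.

\emph{Proof of \textup{(F3)}.} It suffices to find $t$ with $\mu_{-1}=0$. Cauchy's theorem gives $\int_\R F_0'^2/y\,dy=0$, and $F_0'$ is real on the negative axis. Therefore
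\[
  \mu_{-1}=2\int_0^\infty\frac{(\operatorname{Im}F_0')^2}{y}\,dy\ge0\qquad\text{at } t=0 .
\]
We show that $\mu_{-1}\to-\infty$ as $t\to1$. Near the origin, $\Gamma_1$ is the graph of $-|x_1|$. The corner has three preimages on $\Rh$, and on $\Rh$ we have $F_t\to F_1$ smoothly away from them.

One preimage, $y_-=\varphi_1^{-1}(0)$, is negative. As $Q'(0)<0$, the map $F_1$ takes a half-neighbourhood of $y_-$ conformally to the right angle below the graph. Thus $|F_1'|^2\ge c/|y-y_-|$ near $y_-$, and $\int_{-\infty}^0|F_t'|^2/|y|\to\infty$ by Fatou's lemma.

The other two, $\varphi_1^{-1}(\pm\sqrt3)$, are positive. For $t$ close to $1$, the corresponding local inverses of $F_t$ are defined on the part of a fixed disc above the graph. Their imaginary parts are positive and harmonic, vanish on the graph, and converge to a positive limit. The graphs are concave near the origin, so they are touched from above by discs of a fixed radius. By Hopf's lemma $|(F_t^{-1})'|\ge c$ on the graph near the origin. Hence $\int_0^\infty|F_t'|^2/y$ stays bounded.
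\end{proof}

\subsection{Proof of Theorem~\ref{thm:discs}}

\begin{proof}[Proof of Theorem~\ref{thm:discs}]
\emph{Openness.} Let $\omega$ be admissible for $\gamma_0$. We have $Z_{-1}(\infty)=Z_3(0)=0$, while $Z_{-1}(0)$ and $Z_3(\infty)$ are nonzero. By \eqref{eq:dN} and (F2), the derivative of $(N_1\cdot n_1,N_2\cdot n_2)$ with respect to $s$ at $(\gamma_0,0)$ is diagonal and invertible. So for every $\gamma$ near $\gamma_0$ there is a small $s$ to which Lemma~\ref{lem:reduction} applies. Conditions (F2) and (F3) persist by continuity.

\emph{Existence.} Let $\gamma_0$ and $\omega$ be given by Lemma~\ref{lem:planar}, with $\C=\R^2\times\{0\}$, so that $n_i=\pm e_3$. Choose a smooth height function $h_0$ such that $(\gamma_0,h_0)$ is embedded. Fix an arc without double points that is covered once, by a compact interval $I\subset(0,\infty)$. A change of $h_0$ on this arc changes $\Lambda(h_0\circ\omega)$ outside $I$ by
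\[
  -\frac1\pi\int_I\frac{g(z)}{(y-z)^2}\,dz ,
\]
where $g$ is an arbitrary smooth function supported in $I$. The $2$-jets of this one-form at $0$ and $\infty$ are given by the independent moments $\int gz^j$, $j\in\{-4,-3,-2,0,1,2\}$. We may therefore assume that $\Lambda(h_0\circ\omega)\,dy$ has a zero of order exactly two at both folds. We also find $h_1,h_2$, supported in the arc, such that $\Lambda(h_j\circ\omega)$ has the value $\delta_{ij}$ at the $i$-th fold.

Apply the reduction with $s=0$ to $\gamma=(\gamma_0,\eta h)$, where $h=h_0+\sigma_1h_1+\sigma_2h_2$. Then $\eta^{-1}N_i\cdot e_3$ is the value of $\Lambda(h\circ\theta)$ at the $i$-th critical point. It is a $C^1$ function of $(\eta,\sigma)$ and equals $\sigma_i$ at $\eta=0$. Hence both values vanish for some $\sigma=\sigma(\eta)\to0$. For small $\eta>0$ the curve $\gamma$ is embedded, and Lemma~\ref{lem:reduction} gives a folded disc with (F1). Condition (F3) holds by continuity. As $\eta\to0$, the function $\eta^{-1}\nu\cdot e_3$ converges in $C^1(\Rh)$ to $\Lambda(h_0\circ\omega)/\omega'$, which has simple zeros at the folds. This gives (F2).

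\emph{Knot classes.} The crossings of the diagram $\Gamma_0$ can be prescribed freely through $h_0$, and for a suitable choice it represents the unknot. Any knot can be tied into a short arc by finitely many crossing changes. Each of them is effected by pushing a thin band out of the arc and clasping its tip around the arc. The bands can be laid flat over the plane: full twists are traded for kinks, and a remaining half twist for a switch of the two crossings of the clasp. Attaching such flat bands on the outer side of $\Gamma_0$, far from the origin, only enlarges the immersed disc. The new diagram is thus again of the form $Q(\partial\Omega)$, and the construction applies to it.
\end{proof}

\section{Approximate solutions}\label{sec:profile}

From now on $\omega$ is an admissible folded disc. The parameters $q=(a,b,p)$ describe the displacement of the fold at $0$, the rotation of the disc, and the displacement of the fold at $\infty$. We consider the regime
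\[
  0<p\ll1,\qquad W=(W_1,W_2):=p^{-2}(a,b)\ \text{ in a fixed bounded set}.
\]

\subsection{The reduced system}

There are formal power series $\Theta=\omega+\phi_1+\phi_2+\dots$ and $f_{-1},\dots,f_2$ in $q$, where $\phi_j$ is homogeneous of degree $j$ with coefficients in $\cS^0$, such that
\[
  \phi_1=aZ_{-1}+bZ_2+pZ_3,\qquad \phi_j\perp\zeta_{-1},\dots,\zeta_3\ \ (j\ge2),\qquad
  \cT(\Theta)=\sum_{k=-1}^2f_k\zeta_k .
\]
Indeed, denote parts of degree $j$ by a superscript. Then $f^{(0)}=f^{(1)}=0$, and for $j\ge2$ the equation prescribes $\cL\phi_j-\sum f_k^{(j)}\zeta_k\in\cS^{-1}$ in terms of $\phi_1,\dots,\phi_{j-1}$. By Lemma~\ref{lem:L} this determines $f^{(j)}$ and $\phi_j$.

\begin{lemma}[Forces]\label{lem:forces}
The coefficients of $\phi_2'-\kappa p^2y\jy^{-2}$ lie in $\cS^{-2}$. After the substitution $(a,b)=p^2W$, we have $(f_{-1},\dots,f_2)=-p^4\sF(W)+O(p^5)$ as series in $p$, where
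\[
  \sF(W)=\Bigl(\frac\pi2k_0^2(W_1-w_1)^2,\ 0,\ \frac\pi2\kappa^2,\ -2\pi\alpha\kappa(W_2-w_2)\Bigr)
\]
with $k_0=\omega''(0)|\nu'(0)|>0$ and constants $w_1,w_2$.
\end{lemma}

\begin{proof}
All $G^{(j)}$ have coefficients in $\cS^{-1}\subset L^2$, so Lemma~\ref{lem:hopf} holds coefficientwise.

\emph{The fold at $\infty$.} Since $\phi_1$ is smooth on $\Rh$, we have $\cL\phi_2\in\cS^{-2}$. By Lemma~\ref{lem:L}, $\Lambda\phi_2$ and $\phi_2'-cy\jy^{-2}$ lie in $\cS^{-2}$ for a quadratic form $c=c(q)$. With $\tau_\infty=\gamma'(0)$ we have $\tau=\tau_\infty+O(y^{-2})$ and
\[
  \gamma(\Theta)^{(2)}=\tau_\infty\phi_2+(\tau-\tau_\infty)\phi_2+\tfrac12\gamma''(\omega)\phi_1^2 .
\]
The derivatives of the last two terms lie in $\cS^{-2}$ and have integral zero. Using \eqref{eq:H}, \eqref{eq:dG} and $\phi_1=p+2\alpha b/y+O(y^{-2})$, we obtain
\begin{align*}
  G^{(0)}&=2\alpha(\tau_\infty+i\nu_\infty)\,y^{-3}+O(y^{-4}),\\
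  G^{(1)}&=-\bigl(2\alpha b(\tau_\infty+i\nu_\infty)+ip\nu_1\bigr)\,y^{-2}+O(y^{-3}),\\
  G^{(2)}&=c\,\tau_\infty\,y^{-1}+O(|y|^{-2+\delta}),
\end{align*}
and $G^{(j)}=O(|y|^{-1+\delta})$ for all $j$. The vectors $\tau_\infty,\nu_\infty,\nu_1$ are mutually orthogonal. Hence
\begin{align*}
  \Phi^{(2)}&=(4\alpha c-p^2|\nu_1|^2)\,y^{-4}+o(y^{-4}),\\
  \Phi^{(3)}&=-4\alpha bc\,y^{-3}+o(y^{-3}),\\
  \Phi^{(4)}&=c^2y^{-2}+o(y^{-2}).
\end{align*}
We compare this with \eqref{eq:moments}. First, $m_0^{(2)}=m_1^{(2)}=m_2^{(2)}=0$. Since $y^3\omega'=2\alpha Z_3-\beta Z_2$ and $\cT(\Theta)\perp Z_3$, also $m_3^{(2)}=-\beta m_2^{(2)}=0$. Thus $c=\kappa p^2$. The other two expansions give
\[
  m_0=O(|q|^5),\qquad m_1=-\tfrac\pi2\kappa^2p^4+O(|q|^5),\qquad m_2=2\pi\alpha\kappa\,bp^2+O(|q|^4).
\]
After the substitution, the only term of the last remainder that is not $O(p^5)$ is a constant multiple of $p^4$. It defines $w_2$.

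\emph{The fold at $0$.} Let $y_1(q)$ be the formal zero of $\Theta'$ with $y_1(0)=0$, and let $N=\Lambda\gamma(\Theta)(y_1)$. By \eqref{eq:dN},
\[
  N=p^2\bigl(W_1\,\omega''(0)\nu'(0)+N_*\bigr)+O(p^3)
\]
with a constant vector $N_*$. By \eqref{eq:fold},
\[
  m_{-1}:=\int\frac{\Theta'\cT(\Theta)}{z-y_1}\,dz=-\frac\pi2|N|^2 .
\]
So $m=(m_{-1},\dots,m_2)$ is $O(p^4)$. Since $m=(\mathrm{Id}+O(p))f$, we get $f=m+O(p^5)$. In particular $\Phi'(y_1)=O(p^4)$, and \eqref{eq:fold} shows that $N_*$ is orthogonal to $\nu(0)$ and $\tau(0)$. In $\R^3$ it is therefore a multiple of $\nu'(0)$, which defines $w_1$.
\end{proof}

The Gram matrix $\mathsf A=(\mu_{j+k})_{j,k=-1}^2$ of $Z_{-1},\dots,Z_2$ is positive definite. We define the velocities
\[
  \sv(W)=(\sv_{-1},\sv_0,\sv_1,\sv_2)(W)=\mathsf A^{-1}\sF(W).
\]

\begin{lemma}[Stable balance]\label{lem:ode}
There are $W^*\in\R^2$, an inner product $\langle\cdot,\cdot\rangle_*$ on $\R^2$, an open ball $B$ about $W^*$ for this inner product, and $c_0>0$ such that $\sv_1(W^*)=\kappa^4\lambda_*$ and, on $\overline B$,
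\[
  \sv_1\ge c_0,\qquad \bigl\langle W-W^*,(\sv_{-1},\sv_2)(W)\bigr\rangle_*\le-c_0|W-W^*|_*^2 .
\]
\end{lemma}

\begin{proof}
We solve $\mathsf A(0,v_0,v_1,0)=\sF(W^*)$. The two middle rows give $v_0=-\mu_1v_1/\mu_0$ and $v_1=\kappa^4\lambda_*>0$. The last row determines $W_2^*$. The first row reads
\[
  \frac\pi2k_0^2(W_1^*-w_1)^2=\frac{\mu_0^2-\mu_{-1}\mu_1}{\mu_0}\,v_1 .
\]
By (F3) it has a solution $W_1^*<w_1$. The derivative of $(\sv_{-1},\sv_2)$ at $W^*$ is $-\mathsf B\mathsf D$, where $\mathsf B$ is a principal submatrix of $\mathsf A^{-1}$ and $\mathsf D=\operatorname{diag}(\pi k_0^2(w_1-W_1^*),2\pi\alpha\kappa)$. Both matrices are positive definite, and we take $\langle\cdot,\cdot\rangle_*=\langle\mathsf D\,\cdot,\cdot\rangle$.
\end{proof}

\subsection{The profile}

Let $V_W=\sum_{k=-1}^2\sv_k(W)Z_k$. By the definition of $\sv$ and Lemma~\ref{lem:L}, there is a unique $\phi_W\in\cS^0$, orthogonal to all $\zeta_k$, with $\cL\phi_W=\sum\sF_k(W)\zeta_k-V_W$. It is a polynomial in $W$. Fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$, and set
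\[
  \Theta_q=L\mathbf 1_{y>0}+\chi(p^8y)\bigl(\omega-L\mathbf 1_{y>0}+\phi_1+\dots+\phi_4+p^4\phi_W\bigr).
\]
For $\lambda\le p^{20}$ we also regard $\Theta_q$ as a smooth phase of degree one on $\T_\lambda$. By construction,
\begin{equation}\label{eq:coord}
  \Bigl(\int(\Theta_q-\omega)\zeta_k\Bigr)_{k=-1}^3=(a,0,0,b,p),\qquad
  \|\Theta_q-\omega\|_{L^\infty}+\|\Theta_q-\omega\|_X\le Cp .
\end{equation}
In $\cS^0$, the sum $\phi_3+\phi_4+p^4\phi_W$ is $O(p^3)$ and its $q$-derivative is $O(p^2)$. Together with Lemma~\ref{lem:forces} this gives, for $|y|\le p^{-8}$,
\begin{equation}\label{eq:neck}
\begin{aligned}
  \Theta_q&=L\mathbf 1_{y>0}+p+\kappa p^2\log\jy+O\bigl(\jy^{-2}+p^2\bigr),\\
  \Theta_q'&=\kappa p^2y\jy^{-2}+O\bigl(\jy^{-2}+p^{5/2}\jy^{-1}\bigr).
\end{aligned}
\end{equation}
On the interval $|y|\le2p^{-8}$, which contains the support of $\Theta_q'$,
\begin{equation}\label{eq:slope}
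  |\Theta_q'|\le C\bigl(\jy^{-2}+p^2\jy^{-1}+p^9\bigr),\qquad
  |\partial_q\Theta_q'|\le C\bigl(\jy^{-2}+p\jy^{-1}+p^8\bigr).
\end{equation}

\begin{lemma}\label{lem:residual}
On $\T_\lambda$ with $\lambda\le p^{20}$ we have $\|\cT(\Theta_q)+p^4V_W\|_{H^1(-\pi/\lambda,\pi/\lambda)}\le Cp^{9/2}$.
\end{lemma}

\begin{proof}
The periodic kernel differs from $1/(\pi y^2)$ by $O(\lambda^2)$ in $C^1$ for $|y|\le3\pi/(2\lambda)$. This changes $\cT(\Theta_q)$ by $O(\lambda^{3/2}p^{-8})$ in $H^1$, so we may work on $\R$. For fixed $W$ write
\[
  \gamma(\Theta_q)=\sum_{j=0}^4p^ju_j+\varrho,\qquad \gamma'(\Theta_q)=\sum_{j=0}^4p^j\tau_j+\tilde\varrho,
\]
where the sums are the Taylor polynomials of the expressions without the cutoff. Then $u_j,\tau_j\in\cS^0$ and $\Lambda u_j\in\cS^{-1}$. For $i\le2$,
\[
  |\partial^i\varrho|+|\partial^i\tilde\varrho|\le C_\delta\jy^{-i+\delta}\bigl(p^5+p\mathbf 1_{|y|\ge p^{-8}}\bigr).
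\]
Hence $\gamma'(\Theta_q)\cdot\Lambda\varrho$ and $\tilde\varrho\cdot\Lambda u_j$ are $O(p^{9/2})$ in $H^1$. In the remaining sum $\sum p^{i+j}\tau_i\cdot\Lambda u_j$, the terms with $i+j\ge5$ are $O(p^5)$. The others add up to $p^4(\cL\phi_W-\sum\sF_k\zeta_k)=-p^4V_W$.
\end{proof}

The height and the slope of the neck can be read off from Poisson averages. Let
\[
  J(q,R,y_0)=\frac1\pi\int\frac{R\,(y_0-y)}{(y_0-y)^2+R^2}\,\Theta_q'(y)\,dy .
\]

\begin{lemma}\label{lem:poisson}
Let $\lambda\le p^{20}$, $|y_0|\le C$ and $1\le R\le Cp^{-4}$. Then on $\T_\lambda$ we have $RP_R*\Lambda\Theta_q(y_0)=J+O(p^{20})$, and
\begin{equation}\label{eq:dJ}
  |\partial_qJ|\le C(R^{-3/4}+p),\qquad |R\partial_RJ|+|\partial_{y_0}J|\le C(R^{-3/4}+p^2).
\end{equation}
If $R$ is comparable to $p^{-4}$, then
\begin{equation}\label{eq:avg}
  J=-\kappa p^2+O(p^{5/2}),\qquad P_R*\Theta_q(y_0)=\tfrac L2+p+\kappa p^2\log R+O(p^2).
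\end{equation}
\end{lemma}

\begin{proof}
The kernel of $He^{-R\Lambda}$ on $\T_\lambda$ is $\frac{y}{\pi(y^2+R^2)}+O(\lambda^2|y|)$, which gives the first claim. The weight in $J$ and its derivatives under $R\partial_R$ and $\partial_{y_0}$ are bounded by $C\min(\jy/R,R/\jy)$. So \eqref{eq:dJ} follows from \eqref{eq:slope}. For \eqref{eq:avg} we insert \eqref{eq:neck}. The step contributes $L/2+O(1/R)$ to the Poisson average, and the region $|y|\ge p^{-8}$ contributes $O(p^4)$ to both quantities.
\end{proof}

\section{Finite-time blow-up}\label{sec:blowup}

\subsection{Estimates at fixed time}

In this subsection $\lambda\le p^{20}$ and $\eps$ is a smooth function on $\T_\lambda$. We have
\begin{equation}\label{eq:diff}
  \cT(\Theta_q+\eps)-\cT(\Theta_q)=\Lambda\eps+\bar\cK\eps,\qquad \bar\cK=\int_0^1\cK_{\Theta_q+\vartheta\eps}\,d\vartheta .
\end{equation}

\begin{lemma}\label{lem:kernel}
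Each of the operators $\cK_{\Theta_q+\vartheta\eps}$, $0\le\vartheta\le1$, and $\bar\cK$ splits as $\cK^\flat+\cK^\sharp$ with
\begin{align}
  |\cK^\flat f|&\le C\jy^{-3/4}\sup_z\langle z\rangle^{-1/2}|f(z)|,\label{eq:K1}\\
  |\cK^\flat f|&\le C\bigl(\jy^{-2}+p^4\jy^{-3/4}\bigr)\|f\|_{L^\infty},\qquad
  |\cK^\sharp f|\le C\,e[\eps]\,\|f\|_{L^\infty}.\label{eq:K2}
\end{align}
If $p_n\to0$, $\eps_n\to0$ pointwise, $f_n\to f$ pointwise and $|f_n|\le C\jy^{1/2}$, then $\cK_n^\flat f_n\to\cK_\omega f$ in $L^2(\R)$.
\end{lemma}

\begin{proof}
Let $d_q=d(\Theta_q(y),\Theta_q(z))$. The functions $g_i$ in \eqref{eq:K} are bounded by $2C_0d_q^2+2C_0|\eps(y)-\eps(z)|^2$. We define $\cK^\flat$ by truncating them at $\pm2C_0d_q^2$, which gives the bound for $\cK^\sharp$. Where $d_q\ne0$, one of the two points lies in $[-2p^{-8},2p^{-8}]$, and so $\mathsf k(y-z)\le C(y-z)^{-2}$. By \eqref{eq:neck} and \eqref{eq:slope},
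\begin{alignat*}{2}
  |\Theta_q'|&\le C\jy^{-9/8},&\qquad d(\Theta_q,0)&\le C\jy^{-1/8},\\
  |\Theta_q'|&\le C\bigl(\jy^{-2}+p^2\jy^{-7/8}\bigr),&\qquad d(\Theta_q,p)&\le C\bigl(\jy^{-2}+p^2\jy^{1/8}\bigr).
\end{alignat*}
We estimate $d_q$ by the left column if $|y-z|\le\jy/2$, and by the right column otherwise. The first row then gives \eqref{eq:K1} and the second gives \eqref{eq:K2}. The majorant from the first row does not depend on $q$ or $\lambda$, so the last claim follows by dominated convergence.
\end{proof}

\begin{lemma}\label{lem:elliptic}
There is $\eta_0>0$ such that $\|\eps\|_X\le C\|\Lambda\eps+\bar\cK\eps\|_{L^2}$ whenever $p\le\eta_0$, $\|\eps\|_{L^\infty}\le\eta_0$ and $\eps\perp\zeta_{-1},\dots,\zeta_3$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $p_n\to0$ and $\|\eps_n\|_{L^\infty}\to0$ such that $f_n=\eps_n/\|\eps_n\|_X$ satisfies $\Lambda f_n+\bar\cK_nf_n\to0$ in $L^2$. Along a subsequence, $f_n\to f\in X$ locally uniformly and $\Lambda f_n\rightharpoonup\Lambda f$ in $L^2$. By \eqref{eq:e}, $\|\cK_n^\sharp f_n\|_{L^2}\le C\|\eps_n\|_{L^\infty}^2$. So $\bar\cK_nf_n\to\cK_\omega f$ strongly, and $\cL f=0$. By Lemma~\ref{lem:L} and orthogonality, $f=0$. But then $\|f_n'\|_{L^2}=\|\Lambda f_n\|_{L^2}\to0$ and $f_n(0)\to0$, a contradiction.
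\end{proof}

\subsection{Modulation}

For a solution $\theta$ we write
\[
  \theta(\xi+\lambda y,t)=\Theta(y,t)=\Theta_q(y)+\eps(y,t),\qquad \eps\perp\zeta_{-1},\dots,\zeta_3,
\]
with parameters $\xi,\lambda,q$ that depend on $t$. We put
\[
  \psi(y,t)=\lambda\,\partial_t\theta(\xi+\lambda y,t)=-\cT(\Theta),\qquad\text{so that}\quad \|\psi\|_{L^2}=\lambda^{1/2}\|\partial_t\theta\|_{L^2(\T)} .
\]
By \eqref{eq:coord}, the conditions for $k=0,1$ determine $\xi$ and $\lambda$ through the implicit function theorem, as long as $\Theta-\omega$ is small in $X$. The other three conditions then define $q$.

We fix a large constant $M\ge1/\eta_0$, and then take $p_0=p(0)>0$ sufficiently small. We consider initial data that satisfy
\begin{equation}\label{eq:data}
  \lambda<\tfrac14p_0^{20},\qquad W\in B,\qquad \|\eps\|_{L^\infty}<p_0,\qquad \|\psi-p_0^4V_W\|_{H^1}<p_0^{17/4}.
\end{equation}
These conditions are open. By Lemma~\ref{lem:residual} they hold for $\theta(x,0)=\Theta_q(x/\lambda)$ if $W\in B$ and $\lambda$ is small. Let $[0,t^*)$, with $t^*\le T$, be the maximal interval on which the decomposition exists and
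\begin{equation}\label{eq:boot}
  0<p<2p_0,\quad \lambda<p^{20},\quad W\in B,\quad \|\psi\|_{L^2}<Mp^4,\quad \|\eps\|_{L^\infty}<1/M .
\end{equation}
All estimates below refer to this interval. Constants $c,C$ do not depend on $M$ or $p_0$. The symbol $o(1)$ denotes a quantity that tends to zero with the current value of $p$, for fixed $M$ and uniformly over all these solutions. In particular it is as small as we wish if $p_0$ is small.

Lemmas~\ref{lem:residual} and \ref{lem:elliptic} and \eqref{eq:e} give
\begin{equation}\label{eq:eps}
  \|\eps\|_X\le CMp^4,\qquad \|e[\eps]\|_{L^2}\le Cp^4,\qquad \|e[\eps]\|_{L^2(|y|\le p^{-5})}\le CM^2p^{9/2}.
\end{equation}
For the last bound we split the integral that defines $e[\eps]$ at distance $p^{-7}$. The outer part is $O(p^7)$ pointwise. The inner part has norm at most $Cp^{-7/2}\|\eps'\|_{L^2}^2$, because $\|\eps(\cdot+h)-\eps\|_{L^4}^2\le|h|^{3/2}\|\eps'\|_{L^2}^2$.

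We test $\lambda\partial_t\Theta=\psi+(\dot\xi+\dot\lambda y)\Theta'$ with $\zeta_k$. Since $\|\Theta-\omega\|_X\le Cp$, we obtain
\begin{equation}\label{eq:mod}
  (\lambda\dot a,\,-\dot\xi,\,-\dot\lambda,\,\lambda\dot b,\,\lambda\dot p)=\bigl(\mathrm{Id}+O(p)\bigr)\Bigl(\int\psi\zeta_k\Bigr)_{k=-1}^3 .
\end{equation}

\begin{lemma}[Velocity]\label{lem:velocity}
We have $\|\psi-p^4V_W\|_{L^\infty}=o(1)\,p^4$.
\end{lemma}

\begin{proof}
Take any sequence of solutions and times $t_j$ with $p_j\to0$, where the index $j$ denotes values at $t_j$. We pass to subsequences freely and assume $W_j\to W$. By \eqref{eq:eps}, $\eps_j/p_j^4$ converges locally uniformly to some $f\in X$. By \eqref{eq:diff}, \eqref{eq:eps} and Lemmas~\ref{lem:residual} and \ref{lem:kernel},
\begin{equation}\label{eq:weak}
  p_j^{-4}\psi_j\rightharpoonup V_W-\cL f\qquad\text{in } L^2(\R).
\end{equation}
Next consider
\[
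  \Psi_j(y,s)=p_j^{-4}\lambda_j\,\partial_t\theta(\xi_j+\lambda_jy,\,t_j+\lambda_js),\qquad -t_j/\lambda_j\le s\le0 .
\]
The right-hand side of \eqref{eq:mod} is $O(Mp^4)$. So on bounded $s$-intervals we have $\lambda/\lambda_j\to1$, $p/p_j\to1$, $(\xi-\xi_j)/\lambda_j\to0$ and $W-W_j\to0$, and eventually $\|\Psi_j\|_{L^2}\le2M$. Moreover
\[
  \partial_s\Psi_j+\Lambda\Psi_j=-\cK\Psi_j,\qquad \|\cK\Psi_j\|_{L^2}\le C\|\Psi_j\|_{L^\infty}\le C\|\Psi_j\|_{H^{3/4}}
\]
by \eqref{eq:K2}. For $s\le1$ the operator $e^{-s\Lambda}\colon L^2\to H^{3/4}$ has norm at most $Cs^{-3/4}$. Duhamel's formula and the singular Gr\"onwall inequality thus bound $\Psi_j$ in $H^{3/4}$; near the initial time we use \eqref{eq:data}. The equation then bounds $\partial_s\Psi_j$ in $H^{-1/4}$. Hence $\Psi_j$ converges locally uniformly, and by Lemma~\ref{lem:kernel} the limit is a solution of $\partial_s\Psi+\cL\Psi=0$ that is bounded in $L^2(\R)$.

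If $t_j/\lambda_j\to\infty$, then $\Psi(0)=e^{-S\cL}\Psi(-S)$ for all $S>0$. As $\cL\ge0$, this gives $\|\cL\Psi(0)\|_{L^2}\le2M/S$, so $\Psi(0)\in\ker\cL$. If $t_j/\lambda_j$ stays bounded, then $\Psi$ starts in $\ker\cL$ by \eqref{eq:data} and remains there. Since $\cL f$ is orthogonal to the $L^2$-kernel of $\cL$, \eqref{eq:weak} yields $\Psi(0)=V_W$ in both cases.

Finally we repeat the argument with $\Psi_j$ centred at points $y_j\in\T_{\lambda_j}$ with $|y_j|\to\infty$. By \eqref{eq:K2} the limit now solves $\partial_s\Psi+\Lambda\Psi=0$. It is bounded in $L^2$, and it is either ancient or starts from zero. So it vanishes, and the convergence $\Psi_j(0)\to V_W$ is uniform.
\end{proof}

Inserting this in \eqref{eq:mod}, we find
\begin{equation}\label{eq:laws}
\begin{gathered}
  -\dot\lambda=\bigl(\sv_1(W)+o(1)\bigr)p^4,\qquad \lambda\dot W=p^2\bigl((\sv_{-1},\sv_2)(W)+o(1)\bigr),\\
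  |\dot\xi|+\lambda|\dot q|+\|\psi\|_{L^\infty}\le Cp^4 .
\end{gathered}
\end{equation}
By Lemma~\ref{lem:ode}, $W$ stays in a compact subset of $B$, and $cp^4\le-\dot\lambda\le Cp^4$. In particular,
\begin{equation}\label{eq:centre}
  |\xi(t')-\xi(t)|\le C\lambda(t)\qquad\text{for } t'\ge t .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:blowup}}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $r=\lambda/p^4$. Define times $t_n$ by $\lambda(t_n)=4^{-n}\lambda(0)$, as long as they exist. They divide $[0,t^*)$ into intervals $I_n$ with left endpoints $t_n$. The index $n$ denotes values at $t_n$.

\emph{Variation of $p$ on one interval.} As long as $t\in I_n$ and $p$ stays in $[p_n/2,2p_n]$, we have $t-t_n\le Cr_n$ and
\[
  \bigl|\partial_t\,P_{r_n}*\theta(\xi_n,t)\bigr|\le Cr_n^{-1/2}\|\partial_t\theta\|_{L^2}\le CMp_n^2/r_n .
\]
On the other hand, \eqref{eq:avg}, \eqref{eq:centre} and $|\eps|\le CMp^4\jy^{1/2}$ give
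\[
  P_{r_n}*\theta(\xi_n,t)=\tfrac L2+p+\kappa p^2\log p_n^{-4}+O(Mp_n^2).
\]
The function $p\mapsto p+\kappa p^2\log p_n^{-4}$ has slope at least one. By continuity it follows that
\begin{equation}\label{eq:dp}
  |p-p_n|\le CMp_n^2\qquad\text{on } I_n .
\end{equation}
Consequently $\lambda\le\frac12p^{20}$ and $r_{n+1}\le\frac12r_n$. The length of $I_n$ is at most $Cr_n$, and at least $cr_n$ if $t_{n+1}$ exists. In particular $t^*-t\le Cr(t)$, so $t^*$ is finite.

\emph{Estimate of $\|\psi\|_{L^2}$.} On $I_n$ we write $p$ for $p_n$ and use the fixed variables $y=(x-\xi_n)/\lambda_n$ and $s=(t-t_n)/\lambda_n\le Cp^{-4}$. Let $\Psi=\partial_s\theta$, so that $\|\psi\|_{L^2}=(\lambda/\lambda_n)^{1/2}\|\Psi\|_{L^2}$. By \eqref{eq:K2}, \eqref{eq:eps} and \eqref{eq:laws},
\begin{equation}\label{eq:Psi}
  \partial_s(\Psi+\Lambda\theta)=\partial_s\Psi+\Lambda\Psi=h_1+h_2,\qquad |h_1|\le Cp^4\jy^{-2},\quad \|h_2\|_{L^2}\le Cp^8 .
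\end{equation}
The mass $\mathfrak m(s)=\int h_1\,dy$ is the only part of the source for which we need a cancellation in time. Fix $s$, and let $\mathfrak M(\sigma)=\int_{s-\sigma}^s\mathfrak m$ for $0\le\sigma\le s$.

We test \eqref{eq:Psi} with $\pi RP_R$, where $1\le R\le Cp^{-4}$. The right-hand side gives $\mathfrak m+O(p^4/R+p^6)$. On the left we get the time derivative of
\[
  \pi RP_R*(\Psi+\Lambda\theta)(0)=\pi J\Bigl(q,\frac{R\lambda_n}{\lambda},\frac{\xi_n-\xi}{\lambda}\Bigr)+O\bigl(Mp^4R^{1/2}\bigr),
\]
since $\Psi$ and $\Lambda\eps$ are $O(Mp^4)$ in $L^2$. During the time $\sigma$, the quantities $\log\lambda$ and $(\xi_n-\xi)/\lambda$ change by at most $Cp^4\sigma$. By \eqref{eq:laws} and \eqref{eq:dp}, $q$ changes by at most $C\min(p^4\sigma,Mp^2)$. So \eqref{eq:dJ} yields
\[
  |\mathfrak M(\sigma)|\le C\bigl(Mp^4R^{1/2}+p^4\sigma R^{-3/4}+\min(p^5\sigma,Mp^3)+p^6\sigma\bigr).
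\]
For $\sigma\ge M$ we choose $R=(\sigma/M)^{4/5}$, and for $\sigma\le M$ we use $|\mathfrak m|\le Cp^4$. In both cases
\begin{equation}\label{eq:mass}
  |\mathfrak M(\sigma)|\le C\bigl(M^{3/5}p^4\sigma^{2/5}+\min(p^5\sigma,Mp^3)+p^6\sigma\bigr).
\end{equation}

Now we apply Duhamel's formula to \eqref{eq:Psi}. The term $h_2$ contributes at most $Cp^8s\le Cp^4$ in $L^2$. The Fourier transform of $h_1-\mathfrak mP_1$ at frequency $k$ is bounded by $Cp^4|k|^{3/4}$. Hence
\[
  \|e^{-\sigma\Lambda}(h_1-\mathfrak mP_1)\|_{L^2}\le Cp^4\langle\sigma\rangle^{-5/4},
\]
and this part also contributes at most $Cp^4$. What remains is
\[
  \int_0^s\mathfrak m(s-\sigma)P_{1+\sigma}\,d\sigma=\mathfrak M(s)P_{1+s}-\int_0^s\mathfrak M(\sigma)\,\partial_\sigma P_{1+\sigma}\,d\sigma .
\]
By \eqref{eq:mass} and $s\le Cp^{-4}$, its norm is at most
\[
  C\langle s\rangle^{-1/2}|\mathfrak M(s)|+C\int_0^s\langle\sigma\rangle^{-3/2}|\mathfrak M(\sigma)|\,d\sigma\le C\bigl(M^{3/5}+M^{1/2}+1\bigr)p^4 .
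\]
Altogether,
\[
  \|\psi(t)\|_{L^2}\le(\lambda/\lambda_n)^{1/2}\bigl(\|\psi(t_n)\|_{L^2}+C_1M^{3/5}p_n^4\bigr)\qquad\text{on } I_n .
\]
We fix $M$ so large that $C_1M^{3/5}\le M/12$ and that \eqref{eq:data} implies $\|\psi(0)\|_{L^2}\le\frac M4p_0^4$. If $\|\psi(t_n)\|_{L^2}\le\frac M4p_n^4$, then by \eqref{eq:dp}
\[
  \|\psi\|_{L^2}\le\tfrac M3p_n^4\le\tfrac M2p(t)^4\ \text{ on } I_n,\qquad
  \|\psi(t_{n+1})\|_{L^2}\le\tfrac M6p_n^4\le\tfrac M4p_{n+1}^4 .
\]
By induction, $\|\psi\|_{L^2}\le\frac M2p^4$ on $[0,t^*)$.

\emph{The law for $p$.} Fix $\bar t<t^*$ and let $\bar T=\bar t+r(\bar t)$. For $t\le\bar t$ consider
\[
  \cP(t)=P_{\bar T-t}*\theta(\xi(\bar t),t)-\tfrac L2 .
\]
The radius $R=(\bar T-t)/\lambda$ is comparable to $p^{-4}$, and $y_0=(\xi(\bar t)-\xi)/\lambda$ is bounded. So \eqref{eq:avg} and \eqref{eq:eps} give $\cP=(1+o(1))p$. By \eqref{eq:diff},
\[
  (\bar T-t)\dot\cP=RP_R*\bigl(\Lambda\Theta-\cT(\Theta)\bigr)(y_0)=RP_R*\bigl(\Lambda\Theta_q-\cT(\Theta_q)-\bar\cK\eps\bigr)(y_0).
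\]
The first term on the right is $-\kappa p^2+O(p^{5/2})$ by Lemma~\ref{lem:poisson}. The second is $O(p^{5/2})$ by Lemma~\ref{lem:residual}. By \eqref{eq:K1}, $\cK^\flat\eps$ contributes $O(Mp^4R^{1/4})=O(Mp^3)$. The kernel $RP_R$ has $L^2$-norm $O(p^{-2})$, and its norm on $|y|\ge p^{-5}/2$ is $O(p^{-1/2})$. So by \eqref{eq:K2} and \eqref{eq:eps}, $\cK^\sharp\eps$ contributes $O(M^2p^{5/2})$. Thus $(\bar T-t)\dot\cP=-(\kappa+o(1))\cP^2$, and
\begin{equation}\label{eq:plaw}
  \frac1{\cP(\bar t)}=\frac1{\cP(0)}+\int_0^{\bar t}\frac{\kappa+o(1)}{\bar t+r(\bar t)-t}\,dt .
\end{equation}
Each complete interval $I_n\subset[0,\bar t]$ contributes at least $c>0$ to the integral. Therefore
\begin{equation}\label{eq:psum}
  p\le\tfrac32p_0,\qquad p_n\le\frac{C}{p_0^{-1}+n},\qquad \sum_np_n^2\le Cp_0 .
\end{equation}

\emph{Estimate of $\|\eps\|_{L^\infty}$.} Let $D(t)=\|\Theta(t)-\omega\|_{L^\infty}$ and $t\in I_n$. Where $|x-\xi_n|\le r_n$, we have $|\Theta-\omega|\le Cp_n$ by \eqref{eq:coord} and \eqref{eq:eps}. On the complementary arc, the rescaled $\omega$ is within $Cp_n^8$ of $L\Z$. On this arc \eqref{eq:slope}, \eqref{eq:eps} and \eqref{eq:boot} give
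\[
  \|\partial_x\theta(t)\|_{L^2}\le CMp_n^2r_n^{-1/2},\qquad \|\theta(t)-\theta(t_n)\|_{L^2}\le CMp_n^2r_n^{1/2},
\]
so that $|\theta(t)-\theta(t_n)|\le CMp_n^2$ there by interpolation. Hence
\[
  D(t)\le\max\bigl(Cp_n,\ D(t_n)+CMp_n^2\bigr).
\]
With \eqref{eq:data} and \eqref{eq:psum} we obtain $D\le CMp_0$. For small $p_0$ this gives $\|\eps\|_{L^\infty}\le1/(2M)$.

\emph{Conclusion.} Since $\|\Theta-\omega\|_X\le Cp$, we have
\begin{equation}\label{eq:H1}
  \lambda\|\partial_xu\|_{L^2}^2=\mu_0+o(1).
\end{equation}
Suppose that there are only finitely many intervals $I_n$. Then $\lambda$ and $p$ are bounded away from zero. By \eqref{eq:H1} and the continuation criterion, $t^*<T$. The parameters have limits at $t^*$, and all inequalities in \eqref{eq:boot} remain strict there by the estimates above. This contradicts the maximality of $t^*$.

Hence $\lambda\to0$, and $T=t^*<\infty$ by \eqref{eq:H1}. By \eqref{eq:psum} we have $p\to0$, so $\Theta\to\omega$ locally uniformly and all terms $o(1)$ tend to zero as $t\uparrow T$. By \eqref{eq:centre}, $\xi$ converges. Since $r$ is comparable to $T-t$, we have $\int^Tp^2\lambda^{-1}\,dt=\infty$. So $W\to W^*$ by \eqref{eq:laws} and Lemma~\ref{lem:ode}. Now \eqref{eq:plaw} and \eqref{eq:laws} give
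\[
  p(t)=\frac{1+o(1)}{\kappa\,|\log(T-t)|},\qquad -\dot\lambda(t)=\frac{\lambda_*+o(1)}{|\log(T-t)|^4},
\]
and integration over $(t,T)$ yields the rate. Finally, $u(t)$ converges in $L^2$ by the energy inequality. The bound $D\le CMp_0$ shows that $u(T)$ takes values in the arc $\gamma([-CMp_0,CMp_0])$.
\end{proof}

\end{document}
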